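\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Sy}{\mathbb S}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ax}{\mathfrak a}
\newcommand{\OS}{\mathcal O_S}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dens}{dens}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{On the algebraic relations between values of Hecke--Mahler series with arbitrary slopes and intercepts}
\author{Claude}
\date{Autonomous unpublished manuscript}

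\begin{document}
\maketitle

\begin{abstract}
We determine explicitly all the algebraic relations between values of two-variable Hecke--Mahler series at algebraic points. The slopes are arbitrary irrational numbers, which may change from one value to the next, and arbitrary real intercepts are allowed. This solves a problem of Masser in the case of algebraic points. It extends theorems of Masser, of Pellarin, and of Adamczewski and Faverjon, which concern quadratic slopes and zero intercept. For almost all slopes, including the quadratic ones, we also treat all partial derivatives.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction, results.}

Given a positive irrational number $w$ (the \emph{slope}) and a real number $\rho$ (the \emph{intercept}), consider the Hecke--Mahler series
\[
f_{w,\rho}(u,v)=\sum_{l\ge1}\ \sum_{1\le h\le lw+\rho}u^lv^h,\qquad f_w=f_{w,0}.
\]
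It converges when $|u|<1$ and $|u||v|^w<1$. The following problem was extracted by Pellarin \cite{P} from questions of Masser \cite[p.~208]{Mas}.

\medskip\noindent\textbf{Problem.} \emph{For positive irrationals $w_1,\dots,w_m$ and points $(u_i,v_i)$ in the domains of convergence, find the transcendence degree of the field generated by the numbers $u_i$, $v_i$ and $f_{w_i}(u_i,v_i)$.}

\medskip
We solve this problem whenever the points are algebraic, with no restriction on the slopes and with intercepts allowed. Our starting point is the main theorem of \cite{P}.

\begin{theorem}[Pellarin]
Let $w>0$ be a quadratic irrational. The values of $f_w$ at $m$ algebraic points with non-zero coordinates are algebraically independent if and only if certain formal series attached to these points are linearly independent over $\QQ$ (``semi-freeness''). Otherwise a non-trivial rational linear combination of the values is algebraic.
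\end{theorem}

The case $v_i=1$ is due to Masser \cite{Mas}. Adamczewski and Faverjon \cite{AF} extended Masser's theorem to several quadratic slopes lying in distinct fields. For general slopes, each single value is transcendental: after Mahler \cite{Mah} and Loxton and van der Poorten \cite{LP}, this was proved for all $w$ and $\rho$ by Bugeaud and Laurent \cite{BL}. For one slope, $v=1$ and several intercepts, \emph{linear} independence was obtained by Bugeaud, Kim, Laurent and Nogueira \cite{BKLN} and by Luca, Ouaknine and Worrell \cite{LOW1,LOW2}. The question of algebraic independence in that setting is raised in \cite{BKLN}.

Here are some relations which a general answer must account for:
\begin{gather*}
f_w(u,v)+f_w(-u,v)=2f_{2w}(u^2,v),\qquad
f_w(u,v)+f_{1/w}(v,u)=\frac{uv}{(1-u)(1-v)},\\
f_{w,\rho}(u,v)-uf_{w,\rho+w}(u,v)=u\!\!\sum_{1\le h\le w+\rho}\!\!v^h,\qquad
f_w(u,v)=f_{w/2}(u,v^2)+v^{-1}f_{w/2,1/2}(u,v^2).
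\end{gather*}
They come from changing the basis of the lattice $\ZZ^2$, cutting it into cosets, or translating it. We shall prove that these operations explain every relation. The last identity shows that intercepts appear naturally even if one only cares about $\rho=0$.

Let us describe the method. We use no functional equation and no auxiliary function. At every scale $T$, a value splits into a \emph{head}, which is algebraic of logarithmic height $O(T)$, and a \emph{tail}, which is a sparse series of $S$-units. The Subspace Theorem makes heads and tails linearly disjoint. Working at a scale where there are as many relations as possible, we show that a relation of least degree has a vanishing directional derivative. Linear relations, which may involve several slopes, are then excluded by counting the terms of a tail.

Several ingredients have earlier sources. The splitting into head and tail is a form of the repetition with mismatches used in \cite{LOW1}. The way we apply the Subspace Theorem follows Corvaja and Zannier \cite{CZ1,CZ2} and Levin \cite{Le}, with Steinmetz's device for moving coefficients as in \cite{RV}. The use of a sub-leading coefficient is classical in Mahler's method \cite{Ku}, and that of the gradient of a minimal relation comes from the study of gap series \cite{Ni1}. Ultrapowers of number fields were used in this subject by Robinson and Roquette \cite{RR}.

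\subsection{Commensurability and symbols.}

A \emph{triple} is $(w,u,v)$, where $w>0$ is irrational and $u,v$ are non-zero algebraic numbers with $|u|<1$ and $|u||v|^w<1$. To a triple we attach the character and the linear form
\[
\chi(\lambda)=u^lv^h,\qquad \pi(\lambda)=h-lw\qquad(\lambda=(l,h)\in\ZZ^2).
\]
The letter $l$ always denotes the first coordinate of the vector under consideration.

\begin{definition}
A triple $(w',u',v')$, with data $\chi',\pi'$, is \emph{commensurable} with $(w,u,v)$ if there is $g\in\mathrm{GL}_2(\QQ)$ such that $g(1,w')$ is a positive multiple of $(1,w)$, and $\chi'=\chi\circ g$ on a subgroup of finite index of $\ZZ^2\cap g^{-1}\ZZ^2$.
\end{definition}

This is an equivalence relation. For such a $g$ we have $\pi\circ g=\kappa\pi'$ with $\kappa\in\RR^\times$.

\begin{definition}
The \emph{symbol} of $f_{w',\rho'}(u',v')$, relative to $(w,u,v)$ and $g$, is the formal series with distinct real exponents
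\[
\Sy=\sgn(\kappa)\sum_{\lambda\in\ZZ^2}\chi'(\lambda)\,X^{\kappa(\pi'(\lambda)-\rho')}.
\]
\end{definition}

Symbols play the part of the formal series in Pellarin's definition of semi-freeness.

\subsection{The main theorem.}

\begin{theorem}\label{main}
Let $(w_i,u_i,v_i)$ be triples, let $\rho_i\in\RR$, and put $\xi_i=f_{w_i,\rho_i}(u_i,v_i)$ for $1\le i\le m$. Partition the indices into commensurability classes $\mathcal J$. In each class choose a reference triple, and form the symbols $\Sy_i$ relative to it. Then, for $c_1,\dots,c_m\in\Qb$,
\[
\sum_{i=1}^mc_i\xi_i\in\Qb\iff\sum_{i\in\mathcal J}c_i\Sy_i=0\ \text{ for every class }\mathcal J .
\]
These relations generate the ideal of all algebraic relations between the $\xi_i$ over $\Qb$. In particular,
\[
\operatorname{trdeg}_\QQ\QQ(\xi_1,\dots,\xi_m)=\sum_{\mathcal J}\dim_{\Qb}\langle\Sy_i:i\in\mathcal J\rangle .
\]
\end{theorem}

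We shall deduce this from the following special case.

\begin{theorem}\label{normal}
Let $(w_j,u_j,v_j)$, $1\le j\le r$, be pairwise incommensurable triples. For each $j$, let $\rho_{j,1},\rho_{j,2},\dots$ be finitely many real numbers, pairwise incongruent modulo $\ZZ+\ZZ w_j$. Then the numbers $f_{w_j,\rho_{j,i}}(u_j,v_j)$ are algebraically independent.
\end{theorem}

Say that $w$ has \emph{long bounded runs} if, for some $B$, its continued fraction contains arbitrarily long runs of partial quotients not exceeding $B$. Quadratic irrationals have this property, and so do almost all real numbers.

\begin{theorem}\label{deriv}
In theorem \ref{normal}, suppose that $w_1$ has long bounded runs. Then the numbers
\[
\partial_u^a\partial_v^bf_{w_1,\rho_{1,i}}(u_1,v_1)\qquad(a,b\ge0,\ \text{all }i)
\]
are algebraically independent over the field generated by the corresponding numbers with $j\ge2$. So if every $w_j$ has long bounded runs, all the values and all the partial derivatives are algebraically independent.
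\end{theorem}

For quadratic slopes and $\rho=0$, derivatives were studied by Nishioka \cite{Ni2} and by Tanaka and Tanuma (see \cite{Ta}), and a result for one quadratic slope is announced at the end of \cite{P}. We do not know how to remove the hypothesis on $w_1$ from theorem \ref{deriv}.

Here are three consequences of theorem \ref{main}. In the first two, $\alpha$ and the $\alpha_i$ are non-zero algebraic numbers of modulus less than $1$.

\begin{corollary}
Let $w>0$ be irrational, and let $\rho_1,\dots,\rho_m$ be pairwise incongruent modulo $\ZZ+\ZZ w$. Then the numbers $\sum_{l\ge1}\lfloor lw+\rho_i\rfloor\alpha^l$ are algebraically independent.
\end{corollary}

This answers the question of \cite{BKLN} on Sturmian numbers with the same slope. The next statement contains the results of \cite{Mas} and \cite{AF} quoted above.

\begin{corollary}
Let $w_1,\dots,w_r$ be positive irrationals such that $1,w_j,w_{j'}$ are linearly independent over $\QQ$ for $j\ne j'$. Let $\rho_1,\dots,\rho_r$ be real and let $\alpha_1,\dots,\alpha_m$ be distinct. Then the $rm$ numbers $\sum_{l\ge1}\lfloor lw_j+\rho_j\rfloor\alpha_i^l$ are algebraically independent.
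\end{corollary}

The last one confirms the expectation, stated in the appendix of \cite{P}, that a non-quadratic slope admits only ``generic'' relations.

\begin{corollary}
Let $w$ be non-quadratic, let $(w,u_i,v_i)$ be triples, and let $c_i\in\Qb$. If $\sum c_if_w(u_i,v_i)$ is algebraic, then $\sum c_if_{w'}(u_i,v_i)=0$ for every $w'>0$ such that $|u_i||v_i|^{w'}<1$ for all $i$.
\end{corollary}

Theorem \ref{deriv} and the corollaries are proved in the appendix.

\section{Algebraic tools.}

\subsection{Sums over half-planes.}\label{half}

Fix a triple and put $\vartheta=-\log(|u||v|^w)>0$. The function $\log|\chi|$ extends to the linear form
\begin{equation}\label{size}
\log|\chi(\lambda)|=-\vartheta l+\pi(\lambda)\log|v|
\end{equation}
on $\RR^2$. Let $\mathcal H$ be a half-plane bounded by a line of slope $w$. Let $\mathcal C$ be a cone spanned by two rational vectors on which \eqref{size} is negative, containing $(1,w)$ in its interior, and let $a\in\QQ^2$. Sum $\chi$ over the lattice points of $\mathcal H\cap(a+\mathcal C)$.

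Modulo $\Qb$, the result depends neither on $a$ nor on $\mathcal C$. Indeed, up to finitely many points, two such regions differ by rational polygonal regions, and the sums over these are finite combinations of products of convergent geometric series. We call this class modulo $\Qb$ the \emph{sum of $\chi$ over $\mathcal H$}. For the same reason, the sums over complementary half-planes are opposite. The boundary line carries at most one lattice point, so it does not matter. Finally, taking $a=(1,1)$ and $\mathcal C$ with $(1,0)$ as an edge, we see that $f_{w,\rho}(u,v)$ is the sum of $\chi$ over $\{\pi\le\rho\}$.

\subsection{Theorem \ref{normal} implies theorem \ref{main}.}

Consider one class, with reference triple $(w,u,v)$ and data $\chi,\pi$. Let $\chi_i,\pi_i,g_i,\kappa_i$ be the data of its members. Choose $N\ge1$ such that each $\Lambda_i=g_i^{-1}N\ZZ^2$ lies in $\ZZ^2$, and $\chi_i=\chi\circ g_i$ on $\Lambda_i$. For $t\in\RR$ put
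\[
I(t)=f_{w,t/N}(u^N,v^N),\qquad\Sy(t)=\sum_{\lambda\in N\ZZ^2}\chi(\lambda)X^{\pi(\lambda)-t}.
\]
Modulo $\Qb$, the number $I(t)$ is the sum of $\chi$ over the points of $N\ZZ^2$ in $\{\pi\le t\}$. Hence, for $\mu\in N\ZZ^2$,
\[
I(t+\pi(\mu))\equiv\chi(\mu)I(t)\pmod\Qb,\qquad\Sy(t+\pi(\mu))=\chi(\mu)\Sy(t).
\]
Cut $\ZZ^2$ into cosets $\tau+\Lambda_i$ and apply $g_i$. If $\kappa_i<0$, the half-plane is replaced by its complement. With $t_\tau=\kappa_i(\rho_i-\pi_i(\tau))$ we obtain
\[
\xi_i\equiv\sgn(\kappa_i)\sum_\tau\chi_i(\tau)I(t_\tau),\qquad
\Sy_i=\sgn(\kappa_i)\sum_\tau\chi_i(\tau)\Sy(t_\tau).
\]
So there are real numbers $t_1,\dots,t_n$, incongruent modulo $\pi(N\ZZ^2)$, and a single matrix $(a_{ie})$ over $\Qb$, such that
\[
\xi_i\equiv\sum_ea_{ie}I(t_e),\qquad\Sy_i=\sum_ea_{ie}\Sy(t_e).
\]
The series $\Sy(t_e)$ have disjoint supports, so they are linearly independent. The triple $(w,u^N,v^N)$ is commensurable with $(w,u,v)$. Hence theorem \ref{normal} shows that the numbers $I(t_e)$, for all classes together, are algebraically independent. Theorem \ref{main} follows.

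\subsection{Heads and tails.}

From now on, finitely many triples and intercepts are fixed. Let $K\subset\CC$ be a number field containing all the $u$ and $v$. Let $S$ be a finite set of places, containing the infinite ones, such that all the $u$, $v$ and $1-u$ lie in $\Gamma=\OS^\times$. We write $\hgt$ for the absolute logarithmic height.

Fix $d\ge0$. For a monomial $Q(l,h)$ of degree at most $d$, put
\[
f^Q=\sum_{l\ge1}\ \sum_{1\le h\le lw+\rho}Q(\lambda)\chi(\lambda).
\]
These are the values of the derivatives $(u\partial_u)^a(v\partial_v)^bf_{w,\rho}$. \emph{For theorem \ref{normal}, only $d=0$ and $Q=1$ are needed.} Let $[\,\cdot\,]$ be $1$ or $0$ according as the enclosed condition holds or not. For $\mu\in\ZZ^2$ and $T\ge1$, set
\[
\Sigma(\mu,T)=\sum_{l>T}\phi(\lambda)\chi(\lambda),\qquad
\phi(\lambda)=\sum_{e=0}^{d+1}(-1)^e\binom{d+1}eQ(\lambda-e\mu)\,[\pi(\lambda-e\mu)\le\rho].
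\]
The $(d+1)$-th differences of $Q$ vanish, so $\phi$ is supported in the strip $|\pi-\rho|\le(d+1)|\pi(\mu)|$.

\begin{lemma}\label{head}
Let $\mu=(q,p)$ with $q\ge1$, $p\ge0$ and $|\pi(\mu)|\le1$. Then $(1-\chi(\mu))^{d+1}f^Q-\Sigma(\mu,T)$ is an $S$-integer of height $O(T+q)$.
\end{lemma}

\begin{proof}
Expand $(1-\chi(\mu))^{d+1}f^Q$ as a series in the $\chi(\lambda)$. For $l$ greater than a suitable $l_0=O(T+q)$, with $l_0\ge T$, the coefficient of $\chi(\lambda)$ is
\[
\phi(\lambda)-\sum_e(-1)^e\binom{d+1}eQ(\lambda-e\mu)\,[h\le ep].
\]
The last sum vanishes unless $0<h\le(d+1)p$, and for fixed $h$ it is a polynomial in $l$ of degree at most $d$. Sum over $l>l_0$ and add the finitely many terms with $l\le l_0$. The number in the statement then takes the form $U(u,v)/(1-u)^{d+1}$, where $U$ is a Laurent polynomial of degree $O(l_0)$ with integer coefficients of size $l_0^{O(1)}$.
\end{proof}

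A \emph{convergent vector} is $\mu=(q,p)$, where $p/q$ is a convergent of $w$. Let $\mu,\mu'$ be consecutive ones, with large denominators $q<q'$. They form a basis of $\ZZ^2$, the numbers $\pi(\mu),\pi(\mu')$ have opposite signs, and
\[
|\pi(\mu')|<|\pi(\mu)|,\qquad 1/(2q')<|\pi(\mu)|<1/q'.
\]
Moreover, any $\lambda\ne0$ with $|\pi(\lambda)|<|\pi(\mu)|$ has $|l|\ge q'$. Therefore, for every integer $C\ge1$,
\begin{equation}\label{sparse}
\#\{\lambda:\ 0<l\le Y,\ |\pi(\lambda)-\rho|\le C|\pi(\mu)|\}\le(2C+1)(1+Y/q').
\end{equation}

For large $T$, let $\mu(T)$ be the convergent vector with $q\le T<q'$. Define the \emph{tail} and the \emph{head} of $f^Q$ by
\[
F(T)=\frac{\Sigma(\mu(T),T)}{(1-\chi(\mu(T)))^{d+1}},\qquad R(T)=f^Q-F(T).
\]
We extend these definitions linearly to $K$-linear combinations of numbers $f^Q$. By lemma \ref{head} and \eqref{size}, there is $c_0>0$ such that
\begin{equation}\label{RF}
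R(T)\in K,\qquad\hgt R(T)=O(T),\qquad F(T)=O(e^{-c_0T}).
\end{equation}

\section{Arithmetic tools.}

\subsection{Scales.}

We shall compare several infinitely large values of $T$, and ultrapowers are a convenient language for this. Fix a non-principal ultrafilter on $\NN$. An element of ${}^*E$ is a sequence in $E$, and a statement about it is true if it holds on a set of indices belonging to the ultrafilter. Ordinary numbers are called \emph{standard}. A number is \emph{finite} if it is bounded by a standard one, and $\st$ denotes its standard part. The symbols $O$ and $\asymp$ now involve standard constants, and $x=o(y)$ means that $x/y$ is infinitesimal.

We use two basic facts about \emph{internal} objects, that is, those given by sequences of ordinary objects.
\begin{itemize}
\item[(U1)] An internal function with only finite values is bounded by a standard number.
\item[(U2)] An internal set of positive integers which contains all the infinite integers below some infinite bound also contains a finite integer.
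\end{itemize}

A \emph{scale} is a positive infinite $T\in{}^*\RR$. Put
\[
K_T=\{x\in{}^*K:\hgt x=O(T)\},\qquad
\CC_T=\frac{\{z\in{}^*\CC:|z|\le e^{CT}\text{ for some standard }C\}}{\{z\in{}^*\CC:|z|\le e^{-CT}\text{ for every standard }C\}}.
\]
Both are fields. The formula $\nu(z)=\st(-T^{-1}\log|z|)$ defines a non-archimedean valuation on $\CC_T$, trivial on $\CC$. A diagonal argument shows that $\CC_T$ is complete. By Liouville's inequality, $K_T$ embeds in $\CC_T$, and non-zero elements of height $o(T)$ have valuation $0$.

We also need a field of coefficients $k=\{x\in{}^*K:\hgt x=O(\sigma(T))\}$. For theorem \ref{normal} we take $\sigma(T)=1$, so that $k=K$ by Northcott's theorem. For theorem \ref{deriv} we take $\sigma(T)=\log T$. Put
\[
\Gamma_T={}^*\Gamma\cap K_T,\qquad A=k[\Gamma_T]\subset K_T,\qquad L=\operatorname{Frac}A,\qquad\Delta=\Gamma_T/(\Gamma_T\cap k),
\]
and let $\widehat A$ be the closure of $A$ in $\CC_T$. The group $\Delta$ is torsion-free. We write $A_T$, $L_T$ when the scale must be specified. All these fields and rings are unchanged if $T$ is replaced by $T'\asymp T$.

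\subsection{Sums of units.}

Normalise the absolute values of $K$ so that the product formula holds and $H(\mathbf y)=\prod_\pp\|\mathbf y\|_\pp$ is the absolute height, where $\|\cdot\|_\pp$ is the maximum norm. Let $\pp_0$ be the place given by $K\subset\CC$. We rely on the following two results.

\medskip\noindent\textbf{Subspace Theorem} (Schmidt, Schlickewei; see \cite[Theorem 7.2.2]{BG}). \emph{For $\pp\in S$, let $\mathcal L_{\pp,1},\dots,\mathcal L_{\pp,N}$ be independent linear forms over $K$ in $N$ variables, and let $\varepsilon>0$. For all $\mathbf y\in K^N$ outside a finite union of proper subspaces,}
\[
\prod_{\pp\in S}\prod_{j=1}^N\frac{|\mathcal L_{\pp,j}(\mathbf y)|_\pp}{\|\mathbf y\|_\pp}\ge H(\mathbf y)^{-N-\varepsilon}.
\]

\noindent\textbf{Evertse's inequality} (\cite[Theorem 2]{E}, \cite[Proposition 6.2.1]{EG}). \emph{Let $S'\subset S$, $n\ge1$ and $\varepsilon>0$. There is $c>0$ such that, for all $\mathbf x\in\OS^n$ of which no non-empty subsum vanishes,}
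\[
\prod_{\pp\in S}|x_1\cdots x_n|_\pp\prod_{\pp\in S'}|x_1+\dots+x_n|_\pp\ge c\prod_{\pp\in S'}\|\mathbf x\|_\pp\Big(\prod_{\pp\in S}\|\mathbf x\|_\pp\Big)^{-\varepsilon}.
\]

\begin{lemma}\label{gauss}
Let $k'$ be either $k$ or the field of elements of height $o(T)$. Let $n\ge1$ be standard, let $a_1,\dots,a_n\in k'^\times$, and let $\gamma_1,\dots,\gamma_n\in\Gamma_T$ be pairwise distinct modulo $k'^\times$. Then $\nu(\sum a_i\gamma_i)=\min\nu(\gamma_i)$.
\end{lemma}

\begin{proof}
After multiplying by a common denominator, which can be taken in $k'$, we may assume that the $a_i$ are integral. Suppose that some subsum vanishes. Take a minimal one, say $a_1\gamma_1+\dots+a_t\gamma_t=0$, and normalise $\gamma_t=1$. Apply Evertse's inequality to $\mathbf x=(a_i\gamma_i)_{i<t}$, with $S'=S$ and $\varepsilon=1/2$. This gives
\[
\sum_{\pp\in S}\log\|\mathbf x\|_\pp\le2\sum_i\hgt a_i+O(1).
\]
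Since $-a_t$ is the sum of the coordinates of $\mathbf x$, the left side is at least $\hgt(a_1\gamma_1/a_t)-O(1)$. So $\gamma_1\in k'$, a contradiction.

Thus no subsum vanishes. Evertse's inequality with $S'=\{\pp_0\}$ and arbitrary standard $\varepsilon$ now gives $\nu(\sum a_i\gamma_i)\le\min\nu(\gamma_i)$. The reverse inequality is clear.
\end{proof}

Consequently $A$ is the direct sum of the lines $k\gamma$, indexed by $\Delta$. The elements of $\widehat A$ are the series, indexed by $\Delta$, which have finitely many non-zero terms of valuation at most $M$ for each real $M$. We may thus speak of their \emph{terms} and their \emph{support}.

Let $\mu,\mu'$ be consecutive convergent vectors with $q=O(T)$ and $T=O(q')$. By \eqref{size} and \eqref{sparse}, we have $\Sigma(\mu,T)\in\widehat A$, and this series has $O(M)$ terms of valuation at most $M$. If $q'/T$ is infinite, it lies in $A$. In particular,
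\begin{equation}\label{tail}
D\,F(T)\in\widehat A\quad\text{for some non-zero }D\in A.
\end{equation}

\begin{lemma}\label{integer}
Let $k=K$. If $x\in{}^*\OS\cap K_T$ lies in $\widehat A$, then $x\in A$.
\end{lemma}

\begin{proof}
Suppose not, and let $x_M$ be the sum of the terms of $x$ of valuation at most $M$. View $x-x_M$ as the sum of $x$ and of the opposites of these terms. No subsum vanishes, by lemma \ref{gauss} and because $x\notin A$. Clear the standard denominators and apply Evertse's inequality with $S'=\{\pp_0\}$. We obtain
\[
\nu(x-x_M)\le\nu(x)+[K:\QQ]\st(\hgt x/T).
\]
This is absurd for large $M$.
\end{proof}

\subsection{Linear disjointness.}

\begin{proposition}\label{disjoint}
The subfields $K_T$ and $\operatorname{Frac}\widehat A$ of $\CC_T$ are linearly disjoint over $L$.
\end{proposition}

\begin{proof}
Let $z_1,\dots,z_s\in K_T$ be linearly independent over $L$. We show that there is a real $C$, depending only on $\mathbf z$, such that
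\begin{equation}\label{bound}
\nu\Big(\sum z_iF_i\Big)\le\min_i\nu(F_i)+C
\end{equation}
for all $F_1,\dots,F_s\in A$, not all zero. By continuity \eqref{bound} then holds for $F_i\in\widehat A$, and the proposition follows.

The supports of the $F_i$ generate a free abelian subgroup of $\Delta$. Lift it to a subgroup $\mathcal G\simeq\ZZ^n$ of $\Gamma_T$, so that $F_i\in k[\mathcal G]$. Give $\mathcal G$ a total group order for which $\nu$ is non-decreasing. Say $\nu(F_1)$ is minimal. Dividing by the least term of $F_1$, we may assume that this term is $1$. Put $G=\sum z_iF_i$.

Let $U_p$ be the $K$-span of the products of $p$ coefficients of the $F_i$. Its dimension grows at most polynomially, so $\dim U_{p+1}\le2\dim U_p$ for some $p$. Choose bases $\mathcal U'\subset\mathcal U$ of $U_p\subset U_{p+1}$. Choose also finite boxes $\mathcal B'\subset\mathcal B$ in $\mathcal G$, with $|\mathcal B|\le2|\mathcal B'|$, such that $\mathcal B$ contains the product of $\mathcal B'$ by the support of each $F_i$.

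Let $\mathbf y$ be the point whose $N=s|\mathcal U||\mathcal B|$ coordinates are the numbers $b\gamma z_i$, with $b\in\mathcal U$ and $\gamma\in\mathcal B$. They are linearly independent over $K$, by lemma \ref{gauss} and the assumption on $\mathbf z$. So the inequality of the Subspace Theorem holds at $\mathbf y$ for every standard $\varepsilon>0$.

At the places $\pp\ne\pp_0$ we use the coordinate forms. At $\pp_0$ we do the same, except that for $b\in\mathcal U'$ and $\gamma\in\mathcal B'$ we replace the coordinate $b\gamma z_1$ by the $K$-linear form which expresses $b\gamma G$. This form equals the replaced coordinate plus a combination of coordinates with $i\ne1$ or with a larger $\gamma$. So the forms remain independent. The number $N'$ of replaced coordinates is at least $N/4s$.

The elements of $\mathcal B$ are $S$-units. By the product formula, the double product of the Subspace Theorem is therefore at most
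\[
|G/z_1|_{\pp_0}^{N'}\,H(\mathbf z)^NH(\mathcal U)^NH(\mathbf y)^{-N}.
\]
Now $\log H(\mathcal U)=o(T)$, $\log H(\mathbf y)=O(T)$, and $\varepsilon$ is arbitrary. Hence
\[
\nu(G)\le\nu(z_1)+4s[K:\QQ]\st(T^{-1}\log H(\mathbf z)),
\]
which proves \eqref{bound}.
\end{proof}

\subsection{Limits of short fractions.}

The \emph{$T$-length} of $x\in K$ is the least $n$ such that $x$ is a quotient of two sums of at most $n$ products $a\gamma$, where $a\in K$, $\gamma\in\Gamma$, $\hgt a\le n\sigma(T)$ and $\hgt\gamma\le nT$. This extends to an internal function of $x$ and $T$. An element of ${}^*K$ lies in $L_T$ if and only if its $T$-length is finite.

\begin{lemma}\label{short}
Let $\eta\in\CC_T$ satisfy $D\eta\in\widehat A$ for some non-zero $D\in A$. Suppose that $\eta=\lim_{M\to\infty}U_M/V_M$, where $U_M,V_M\in A$ have a bounded number of terms. Then $\eta\in L$.
\end{lemma}

\begin{proof}
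Replacing $\eta$ and $U_M$ by $D\eta$ and $DU_M$, we may assume $\eta\in\widehat A$. Normalise $V_M$ so that $1$ is one of its terms of least valuation. Then $\nu(V_M\eta-U_M)\to\infty$. After passing to a subsequence, we can write
\[
U_M=U_M'+U_M'',\qquad V_M=V_M'+V_M'',
\]
where $U_M'$ and $V_M'\ne0$ are supported in a fixed finite set, while each $\delta\in\Delta$ lies in the support of $U_M''$ or $V_M''$ for only finitely many $M$.

Fix $\delta\in\Delta$. For large $M$, the terms of index $\delta$ in $V_M\eta-U_M$ and in $U_M''$ vanish. So does the term of index $\delta$ in $V_M''\eta$, because only the finitely many terms of $\eta$ of valuation at most $\nu(\delta)$ can contribute to it. Hence the term of index $\delta$ in $V_M'\eta-U_M'$ vanishes for large $M$.

As $\delta$ varies, these are $k$-linear conditions on a pair $(U_M',V_M')$ which lies in a fixed space of finite dimension. Finitely many of them imply all the others. So $V_M'\eta=U_M'$ for large $M$.
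\end{proof}

\subsection{Frames.}

A \emph{frame} of a triple at the scale $T$ is a pair $(\mu,\mu')$ of consecutive convergent vectors with $q'\asymp T$. Its \emph{lattice} is $\Lambda=\ZZ\mu+\ZZ\mu'$, with standard coefficients. The map $\lambda\mapsto(l/T,T\pi(\lambda))$ has determinant $1$ and sends $\mu,\mu'$ to finite vectors. Cramer's rule and \eqref{size} give the following facts.
\begin{itemize}
\item[(F1)] $\Lambda$ is the set of $\lambda\in{}^*\ZZ^2$ with $l=O(T)$ and $\pi(\lambda)=O(1/T)$. The forms $l^\circ=\st(l/T)$ and $\pi^\circ=\st(T\pi)$ identify it with a lattice of $\RR^2$. We have $\pi^\circ(\mu)\ne0$, and $\nu(\chi(\lambda))=\vartheta\,l^\circ(\lambda)$ on $\Lambda$.
\item[(F2)] For $\rho\in\RR$, the $\lambda\in{}^*\ZZ^2$ with $l=O(T)$ and $\pi(\lambda)-\rho=O(1/T)$ form a coset $\tau+\Lambda$. To find $\tau$, round the coordinates of $(0,\rho)$ in the basis $\mu,\mu'$.
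\item[(F3)] If $\lambda\in{}^*\ZZ^2$, and both $\pi(\lambda)$ and $\log|\chi(\lambda)|$ are finite, then $\lambda$ is standard.
\end{itemize}

\begin{lemma}\label{comm}
Suppose that two triples have frames at the same scale, with lattices $\Lambda_1,\Lambda_2$. If $\chi_2(n\Lambda_2)\subset\chi_1(\Lambda_1)$ for a standard $n\ge1$, then the triples are commensurable.
\end{lemma}

\begin{proof}
The second frame is a basis of ${}^*\ZZ^2$. So there is a matrix $g_0$ over ${}^*\ZZ$ with $g_0\Lambda_2\subset\Lambda_1$ and $\chi_1(g_0\lambda)=\chi_2(n\lambda)$ for all $\lambda\in{}^*\ZZ^2$.

A standard vector $x$ has coordinates $O(T)$ in the second frame, so $\pi_1(g_0x)$ is finite. The value of the linear form $\log|\chi_1|$ at $g_0x$ is finite too. Hence $g_0$ is standard, by (F3).

The vector $x=(1,w_2)$ has coordinates $O(1/T)$ in the second frame. So the standard number $\pi_1(g_0x)$ is infinitesimal, hence zero. Thus $g_0x$ is a multiple of $(1,w_1)$, and the multiplier is positive by \eqref{size}. The image of $g_0$ is a rational subspace containing $(1,w_1)$, so $g_0$ is invertible. Take $g=g_0/n$.
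\end{proof}

\section{End of proof of theorem \ref{main}.}

It remains to prove theorem \ref{normal}. It follows at once from propositions \ref{alg} and \ref{lin} below.

\subsection{Looking for a good scale.}

Let $\xi=(\xi_1,\dots,\xi_m)$ be a list of $K$-linear combinations of numbers $f^Q$, with heads $R(T)$ and tails $F(T)$. Call a non-empty set $\mathcal T$ of scales \emph{stable} if for each $T\in\mathcal T$ there is an infinite $N$ with $[T,NT]\subset\mathcal T$.

\begin{proposition}\label{good}
Every stable set contains a scale $T$ with the following property. If $P\in K[X_1,\dots,X_m]$ vanishes at $\xi$, and $\theta:\CC_T\to K_T$ is $K_T$-linear with $\theta(1)=0$, then
\begin{equation}\label{tangent}
\sum_{i=1}^m\theta(\xi_i)\,\partial_iP(\xi)=0\quad\text{in }\CC_T.
\end{equation}
\end{proposition}

\begin{proof}
Consider the $K_T$-span of $1,\xi_1,\dots,\xi_m$ in $\CC_T$, and let $1+s$ be its least dimension for $T\in\mathcal T$. Call $(T,I)$ a \emph{minimal pair} if $T\in\mathcal T$, $|I|=s$, and this space is spanned by $1$ and the $\xi_i$ with $i\in I$. These elements then form a basis.

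It suffices to find a minimal pair for which the $\xi_i$, $i\in I$, are algebraically independent over $K_T$. Indeed, write $\xi=g_0+\sum_{i\in I}\xi_ig_i$ with $g_0,g_i\in K_T^m$. Then $P(g_0+\sum Y_ig_i)$ is the zero polynomial. So $\nabla P(\xi)\cdot g_i=0$ for $i\in I$, which gives \eqref{tangent}.

Suppose that there is no such pair. Order the monomials by degree, then lexicographically. Among all minimal pairs $(T,I)$ and all monic $G\in K_T[X_i:i\in I]$ vanishing at $\xi$ in $\CC_T$, choose one for which the leading monomial $X^\alpha$ of $G$ is least.

The relation $G(\xi)=0$, and the linear relations expressing the other $\xi_i$ in our basis, hold in ${}^*\CC$ with errors at most $e^{-N^2T}$ for some infinite $N$. We may assume $[T,NT]\subset\mathcal T$. For every $T'\in[T,NT]$, these relations therefore hold in $\CC_{T'}$, and $(T',I)$ is a minimal pair.

Fix such a $T'$. The polynomial $G(R(T')+X)$ has leading term $X^\alpha$ and vanishes at $F(T')$. By the choice of $\alpha$, the monomials in the $F_i(T')$, $i\in I$, which precede $X^\alpha$ are linearly independent over $K_{T'}$. So \eqref{tail} and proposition \ref{disjoint} show that
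\[
G(R(T')+X)\in L_{T'}[X].
\]
Taking $T'=T$, we see that the coefficients of top degree of $G$ lie in $L_T$.

Choose $j$ with $\alpha_j\ge1$. The coefficient of $X^\alpha/X_j$ in $G(R+X)$ has the form $b+E(R)$. Here $b\in K_T$, and $E$ is a linear form in the variables indexed by $I$, whose coefficients are integer multiples of coefficients of top degree of $G$. The coefficient of $R_j$ in $E$ is $\alpha_j\ne0$.

Thus $b+E(R(T'))$ has finite $T'$-length for every $T'\in[T,NT]$. By (U1), these lengths have a standard bound. Take $T'=MT$ with $M$ a standard integer, and let $M\to\infty$. By \eqref{RF}, the numbers $b+E(R(MT))$ converge in $\CC_T$ to
\[
\eta=b+E(\xi)=\big(b+E(R(T))\big)+E(F(T)).
\]
The first summand lies in $L_T$. In view of \eqref{tail}, lemma \ref{short} applies and gives $\eta\in L_T$. Hence $E(\xi)\in K_T$. This contradicts the fact that $1$ and the $\xi_i$, $i\in I$, form a basis.
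\end{proof}

\subsection{Algebraic independence.}

In the rest of this section, $d=0$ and $k=K$. Put $\Log\gamma=(\log|\gamma|_\pp)_{\pp\in S}$. The \emph{axis} of a triple is the line of $\RR^S$ spanned by $\Log u+w\Log v$. The $\pp_0$-coordinate of this vector is negative.

For an axis $\ax$, let $\Gamma^\ax$ be the group of those $\gamma\in\Gamma_T$ for which $\Log\gamma$ is at finite distance from ${}^*\ax$. Put $A^\ax=K[\Gamma^\ax]$, and define $L^\ax$ and $\widehat A^\ax$ accordingly. For a triple with axis $\ax$ and $\lambda$ with $l=O(T)$ and $\pi(\lambda)$ finite, we have $\chi(\lambda)\in\Gamma^\ax$. So \eqref{tail} holds with $A^\ax$ in place of $A$. For $\gamma\in\Gamma^\ax$ and $\gamma'\in\Gamma^{\ax'}$ with $\ax'\ne\ax$, it is clear that
\begin{equation}\label{axes}
\hgt\gamma=O\big(1+\big|\log|\gamma|\big|\big),\qquad\hgt\gamma=O\big(1+\hgt(\gamma/\gamma')\big).
\end{equation}
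The second estimate gives $\Gamma^\ax\cap\Gamma^{\ax'}=\Gamma$. The first shows that an element of $\Gamma^\ax\setminus\Gamma$ is infinite or infinitesimal. By clearing denominators and dividing by the largest unit which occurs, we deduce:
\begin{itemize}
\item[$(*)$] \emph{every non-zero vector with coordinates in $L^\ax$ is proportional, over $L^\ax$, to a vector infinitely close to a non-zero vector with coordinates in $K$.}
\end{itemize}

\begin{lemma}\label{split}
For each of finitely many axes $\ax$, let $e_{\ax,1},e_{\ax,2},\ldots\in\widehat A^\ax$ be finitely many series such that $1,e_{\ax,1},e_{\ax,2},\dots$ are linearly independent over $L^\ax$. Then $1$ and all the $e_{\ax,j}$ are linearly independent over $K_T$.
\end{lemma}

\begin{proof}
By proposition \ref{disjoint}, it is enough to consider a relation $\sum_\ax E_\ax\in A$, where $E_\ax=\sum_ja_{\ax,j}e_{\ax,j}$ and $a_{\ax,j}\in A$. The support of $E_\ax$ lies in finitely many cosets of $\Gamma^\ax/\Gamma$. Cosets belonging to different axes share at most one point. So each $E_\ax$ has finite support.

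Write $a_{\ax,j}=\sum_\beta\beta\,a_{\ax,j,\beta}$, where $\beta$ runs over representatives of $\Gamma_T/\Gamma^\ax$ and $a_{\ax,j,\beta}\in A^\ax$. Each sum $\sum_ja_{\ax,j,\beta}e_{\ax,j}$ has finite support, so it lies in $A^\ax$. Hence every $a_{\ax,j,\beta}$ is zero.
\end{proof}

\begin{proposition}\label{alg}
For $1\le i\le m$, let $\xi_i$ be a $K$-linear combination of values $f_{w,\rho}(u,v)$ whose triples all have the same axis $\ax_i$. If $1,\xi_1,\dots,\xi_m$ are linearly independent over $K$, then $\xi_1,\dots,\xi_m$ are algebraically independent.
\end{proposition}

\begin{proof}
Take a counterexample with $m$ minimal, and a non-zero $P\in K[X]$ of least degree with $P(\xi)=0$. Call \emph{block} of $\ax$ the set of $i$ with $\ax_i=\ax$. We shall find a non-zero $c\in K^m$, supported in one block, such that
\begin{equation}\label{direction}
\nabla P(\xi)\cdot c=0.
\end{equation}
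The polynomial $\nabla P\cdot c$ has smaller degree than $P$, so it must then vanish identically. Hence $P$ is a polynomial in $m-1$ independent linear forms over $K$, each involving a single block. This contradicts the minimality of $m$ if $m>1$, and is absurd if $m=1$.

Let $T$ be given by proposition \ref{good}, applied to the set of all scales. For each axis $\ax$, choose $e_{\ax,j}\in\widehat A^\ax$ which form, together with $1$, a basis of the $L^\ax$-span of $1$ and the tails $F_i(T)$ of the block of $\ax$.

\medskip\noindent\emph{First case: some $e_{\ax,1}$ exists.} By lemma \ref{split}, there is a $K_T$-linear form $\theta$ which is $1$ on $e_{\ax,1}$ and vanishes on $1$ and on all the other $e_{\ax',j}$. The vector $(\theta(\xi_i))_i$ is non-zero, is supported in the block of $\ax$, and has coordinates in $L^\ax$. Rescale it by $(*)$ and take standard parts in \eqref{tangent}. This gives \eqref{direction}.

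\medskip\noindent\emph{Second case: all the tails lie in $L$.} Then there is $a\in K_T^m$ such that $\epsilon=\xi-a\in{}^*\CC^m$ vanishes in $\CC_T$. Since $K_T$ embeds in $\CC_T$, we have $P(a)=0$. Since $\xi_1\notin K$, we have $\epsilon\ne0$. Put
\[
T_1=-\log\max_i|\epsilon_i|.
\]
Then $T_1/T$ is infinite.

We first show that $\epsilon_i$ lies in the closure of $L_{T_1}^{\ax_i}$. Define the $(T,\ax)$-length like the $T$-length, with the extra condition that each $\Log\gamma$ is within distance $n$ of $\ax$. Let $n\le T_1/T$ be an infinite integer, and put $T'=T_1/n$. In $\CC_{T'}$ we have $\epsilon=0$, so
\[
F_i(T')=a_i-R_i(T')\in K_{T'}.
\]
By lemma \ref{split}, this element lies in $L_{T'}^{\ax_i}$. So the $(T',\ax_i)$-length of $a_i-R_i(T')$ is finite, and in particular at most $n$, for every $i$. By (U2), the bound by $n$ also holds for some finite $n$. For that $n$ we have $T'\asymp T_1$, and our claim follows from
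\[
\epsilon_i=(R_i(T')-a_i)+F_i(T').
\]

We now work at the scale $T_1$. Let $k^\ax$ be the field generated over $K$ by the elements of $\Gamma^\ax$ of valuation $0$. By \eqref{axes}, its elements have height $o(T_1)$. Expanding denominators in geometric series, we see that every element of $L^\ax$ is congruent, modulo elements of valuation at least $2$, to a finite $k^\ax$-linear combination of elements of $\Gamma^\ax$. Therefore
\[
\nu\Big(\epsilon-\sum_\gamma\gamma\,c_\gamma\Big)\ge2
\]
coordinatewise, for a finite sum of the following kind. Each term belongs to an axis $\ax$: we have $\gamma\in\Gamma^\ax$ with $\nu(\gamma)<2$, and $c_\gamma$ is a non-zero vector over $k^\ax$ supported in the block of $\ax$. The $\gamma$ belonging to the same axis have distinct valuations.

Since $\min_i\nu(\epsilon_i)=1$, the sum is not empty, and all $\nu(\gamma)\ge1$. By \eqref{axes}, no quotient of two of the $\gamma$ has height $o(T_1)$. Taylor's formula, applied to $P(a+\epsilon)=P(a)=0$, gives
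\[
\nu\Big(\sum_\gamma\big(\nabla P(a)\cdot c_\gamma\big)\gamma\Big)\ge2.
\]
The coefficients $\nabla P(a)\cdot c_\gamma$ have height $o(T_1)$. By lemma \ref{gauss}, they all vanish. Rescale one $c_\gamma$ by $(*)$ and take standard parts. Since $a$ is infinitely close to $\xi$, we obtain \eqref{direction}.
\end{proof}

\subsection{Linear independence.}

\begin{proposition}\label{lin}
Under the hypotheses of theorem \ref{normal}, the numbers $1$ and $f_{w_j,\rho_{j,i}}(u_j,v_j)$ are linearly independent over $K$.
\end{proposition}

\begin{proof}
Suppose that $\xi=\sum c_{j,i}f_{w_j,\rho_{j,i}}(u_j,v_j)\in K$, with $c_{j,i}\in K$ not all zero. We may assume that $\xi$ and the $c_{j,i}$ are integral, and that some $c_{1,i}\ne0$. We drop the index $j=1$ from the notation. Choose consecutive convergent vectors $\mu,\mu'$ of $w$ with $q$ infinite and $\pi(\mu)>0$. They form a frame at the scale $T=q'$. Let $\Lambda$ be its lattice.

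For each $j\ge2$ we choose a convergent vector $\mu_j$ of $w_j$, and put $x_j=\chi_j(\mu_j)$.
\begin{itemize}
\item Suppose that the $j$-th triple has a frame at the scale $T$. By lemma \ref{comm}, we can take for $\mu_j$ a vector of this frame such that no positive power of $x_j$ lies in $\chi(\Lambda)$. Let $D_1$ be the product of the $1-x_j$ over these $j$.
\item Otherwise take $\mu_j=\mu_j(T)$. Then $\nu(x_j)=0$, and by \eqref{sparse} each $\Sigma(\mu_j,T)$ is equal in $\CC_T$ to an $S$-integer of $A$. Let $D_0$ be the product of the $1-x_j$ over these $j$.
\end{itemize}
For $H\in\widehat A$, let $\dens H$ be the upper limit, as $M\to\infty$, of $1/M$ times the number of terms of $H$ of valuation at most $M$. In the first case above, each $\Sigma(\mu_j,T)$ has finite density, by \eqref{sparse}.

\medskip\noindent\emph{An upper bound.} Let $n\ge1$ be standard. By lemma \ref{head},
\[
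D_0D_1(1-\chi(n\mu))\,\xi=B_n+D_0\big(D_1Y_n+(1-\chi(n\mu))Z\big)\quad\text{in }\CC_T.
\]
Here $B_n\in{}^*\OS\cap K_T$, the series $Z\in\widehat A$ has finite density and does not depend on $n$, and
\[
Y_n=-\sum_ic_i\sum_{\substack{l>T\\ 0<\pi(\lambda)-\rho_i\le n\pi(\mu)}}\chi(\lambda).
\]
The left side lies in ${}^*\OS\cap K_T$. By lemma \ref{integer}, the series $D_0(D_1Y_n+(1-\chi(n\mu))Z)$ has finite support. All the terms of $D_0\ne0$ have valuation $0$, so multiplication by $D_0$ acts injectively on the part of a series which has a given valuation. Hence $D_1Y_n+(1-\chi(n\mu))Z$ has finite support, and
\begin{equation}\label{upper}
\dens(D_1Y_n)\le2\dens Z\qquad\text{for all }n.
\end{equation}

\noindent\emph{A lower bound.} Let $\tau_i+\Lambda$ be the coset attached to $\rho_i$ by (F2). Suppose that $\chi(\tau_i-\tau_{i'}+\lambda)\in\Gamma$ for some $\lambda\in\Lambda$. By (F3), the vector $\tau_i-\tau_{i'}+\lambda$ is standard. Its image under $\pi$ is infinitely close to $\rho_i-\rho_{i'}$, hence equal to it. So $i=i'$ and $\lambda=0$. Thus $\chi$ embeds $\Lambda$ in $\Delta$, and the $\chi(\tau_i)$ lie in distinct cosets of its image.

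Formal sums indexed by $\Delta$, with arbitrary support, form an $A$-module. Let $\mathcal M$ be the submodule of those which are invariant under multiplication by $\chi(\Lambda)$ and are supported in finitely many cosets of its image. By the above,
\[
\Theta=-\sum_ic_i\sum_{\lambda\in\Lambda}\chi(\tau_i+\lambda)
\]
is a non-zero element of $\mathcal M$.

Each factor $1-x_j$ of $D_1$ acts injectively on $\mathcal M$. Indeed, suppose that $x_j\Theta'=\Theta'\ne0$. Then $x_j$ permutes the cosets which support $\Theta'$. So $x_j^e=\gamma\chi(\lambda)$ for some $e\ge1$, $\gamma\in\Gamma$ and $\lambda\in\Lambda$. It follows that $\Theta'=\gamma\Theta'$, so $\gamma=1$, contrary to the choice of $x_j$.

Therefore $D_1\Theta\ne0$. So there is $\beta\in\Gamma_T$ such that $D_1\Theta$ has a non-zero term at $\beta\chi(\lambda)$ for every $\lambda\in\Lambda$. This term involves only finitely many terms of $\Theta$, whose positions are obtained from $\lambda$ by fixed translations. Hence there is a real $C$, independent of $n$, such that $D_1Y_n$ has the same term at $\beta\chi(\lambda)$ whenever
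\[
l^\circ(\lambda)>C\quad\text{and}\quad C<\pi^\circ(\lambda)<n\pi^\circ(\mu)-C.
\]
Counting the points of the lattice $\Lambda$ in this half-strip, with the help of (F1), we find that $\dens(D_1Y_n)\to\infty$ as $n\to\infty$. This contradicts \eqref{upper}.
\end{proof}

Theorems \ref{normal} and \ref{main} are now proved.

\section{Appendix.}

\subsection{Derivatives: proof of theorem \ref{deriv}.}

Take $\sigma(T)=\log T$, and again drop the index $j=1$. Fix $d$. Let $\xi$ consist of the numbers $\xi_{i,Q}=f^Q$ attached to the first triple, for all intercepts $\rho_i$ and all monomials $Q$ of degree at most $d$, together with some algebraically independent numbers $f^Q$ attached to the other triples. We must show that $\xi$ is algebraically independent. Suppose not, and let $P\in K[X]$ be a non-zero relation of least degree. It involves at least one of the variables $X_{i,Q}$.

Let $\mathcal T$ be the set of scales $T$ for which there is an infinite $N$ such that $q'\le(B+1)q$ whenever $q<q'$ are consecutive denominators of $w$ and $[q,q']$ meets $[T/N,NT]$. The hypothesis on $w$ makes $\mathcal T$ non-empty, and it is stable. Let $T\in\mathcal T$ be given by proposition \ref{good}.

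Choose a frame $(\mu,\mu')$ with $\pi(\mu)>0$, and let $\Lambda$ be its lattice. It contains all the convergent vectors at a finite number of steps from $\mu$. On these, both $l^\circ$ and $\pi^\circ$ take arbitrarily small non-zero values. So both forms have dense image, and they are injective on $\Lambda$. In particular, $\chi$ embeds $\Lambda$ in $\Delta$, by (F1).

Let $\tau_i+\Lambda$ be the coset attached to $\rho_i$ by (F2), and put $t_i=\st\big(T(\rho_i-\pi(\tau_i))\big)$. We choose the $\tau_i$ so that any two of the $t_i$ are either equal or incongruent modulo $\pi^\circ(\Lambda)$. For $t\in\RR$ and $Q\in k[l,h]$ of degree at most $d$, define
\[
H(t,Q)=\sum_{\substack{\lambda\in\Lambda\\ l^\circ(\lambda)>0}}\ \sum_{e=0}^{d+1}(-1)^e\binom{d+1}eQ(\lambda-e\mu)\,[\pi^\circ(\lambda-e\mu)\le t]\,\chi(\lambda)\in\widehat A.
\]
Put $D=(1-\chi(\mu))^{d+1}$. By lemma \ref{head},
\begin{equation}\label{jet}
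D\,\xi_{i,Q}\equiv\chi(\tau_i)\,H\big(t_i,Q(\tau_i+\cdot)\big)\pmod{K_T},
\end{equation}
since the right side differs from the series $\Sigma(\mu,T)$ in only finitely many terms. Let $\mathcal E$ be the $L$-span of $1$ and of the series $\Sigma(\mu_j(T),T)$ attached to the other triples.

\begin{lemma}\label{jets}
The series $H(t,Q)$, where $t$ runs over the distinct values of the $t_i$ and $Q$ over the monomials of degree at most $d$, are linearly independent over $L$ modulo $\mathcal E$.
\end{lemma}

\begin{proof}
Take a non-trivial relation with coefficients in $A$, and put the $H(t,Q)$ on the left side. After multiplying by a unit, we may assume that some coefficient on the left has a term in $k\chi(\Lambda)$. We compare the coefficients of $\chi(\lambda)$, for $\lambda\in\Lambda$, on both sides.

On the left, they are those of a finite sum $\sum_{t,\beta}\chi(\beta)H(t,Q_{t,\beta})$, where $\beta\in\Lambda$ and the $Q_{t,\beta}\in k[l,h]$ are not all zero. For large $l^\circ(\lambda)$, the coefficient of $\chi(\lambda)$ in $H(t,Q)$ is $0$ if $\pi^\circ(\lambda)\le t$, and is $-Q(\lambda)$ if $t<\pi^\circ(\lambda)\le t+\pi^\circ(\mu)$. The numbers $t+\pi^\circ(\beta)$ are distinct. Consider the least one with $Q_{t,\beta}\ne0$. Just above it there is a half-strip
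\[
\mathcal V=\{t'<\pi^\circ<t'',\ l^\circ>C\}
\]
on which the coefficient of the left side is a non-zero polynomial $E(\lambda)$.

Apart from an element of $A$, the right side is a finite sum of series $a\gamma\,\Sigma(\mu_j(T),T)$, with $a\in k$ and $\gamma\in\Gamma_T$, for which $\mu_j(T)$ and its successor form a frame. Let $\Lambda_j$ be the lattice of this frame. Such a series is indexed by a coset of $\Lambda_j$, and its coefficients are given by one polynomial on each component of the complement of finitely many lines. It can contribute to the coefficient of $\chi(\lambda)$ only for $\lambda$ in one coset of
\[
\Lambda'=\{\lambda\in\Lambda:\chi(\lambda)\in k^\times\chi_j(\Lambda_j)\}.
\]
If $\Lambda'$ has rank at most $1$, this coset lies on a line. Otherwise $\chi_j$ embeds $\Lambda_j$ in $\Delta$, and we can write
\[
\chi_j(\varphi(\lambda))=\psi(\lambda)\chi(\lambda)\qquad(\lambda\in\Lambda'),
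\]
with an injective homomorphism $\varphi:\Lambda'\to\Lambda_j$ and a character $\psi:\Lambda'\to k^\times$. By lemma \ref{comm}, $\psi$ is non-trivial on every subgroup of finite index. Off finitely many lines, the contribution of our series is then piecewise a polynomial times a translate of $\psi$.

Shrink $\mathcal V$ to a half-strip of the same kind which avoids all these lines and the support of the element of $A$. Let $\Lambda''\subset\Lambda$ be a subgroup of finite index contained in all the groups $\Lambda'$ of rank $2$. We obtain
\begin{equation}\label{exppoly}
E(\lambda)=\sum_\psi E_\psi(\lambda)\psi(\lambda)\qquad(\lambda\in\Lambda''\cap\mathcal V),
\end{equation}
with polynomials $E_\psi$ and non-trivial characters $\psi$ of $\Lambda''$.

The group $\Lambda''$ has bases $\lambda_1,\lambda_2$ on which $\pi^\circ$ is arbitrarily small. So $\Lambda''\cap\mathcal V$ contains boxes $\{\lambda_0+a\lambda_1+b\lambda_2:0\le a,b\le n\}$ with $n$ arbitrarily large. In any basis, the difference of the two sides of \eqref{exppoly} satisfies a linear recurrence of bounded order in each variable. Hence \eqref{exppoly} holds on all of $\Lambda''$. Exponential polynomials with distinct characters are linearly independent, so $E=0$. This is a contradiction.
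\end{proof}

We can now conclude. Choose a value $t$ such that $P$ involves some variable $X_{i,Q}$ with $t_i=t$. Let $I$ be the set of all such $i$, and let $i_0\in I$ be such that the first coordinate of $\tau_{i_0}$ is least. Fix a standard $\lambda\in\ZZ^2$.

By lemma \ref{jets} and proposition \ref{disjoint}, there is a $K_T$-linear form $\theta$ which vanishes on $\mathcal E$ and on the $H(t_i,Q)$ with $t_i\ne t$, and which satisfies
\[
\theta(H(t,Q))=D\,\chi(-\tau_{i_0})\,Q(\lambda-\tau_{i_0})\qquad\text{for all }Q.
\]
By \eqref{jet}, the identity \eqref{tangent} becomes
\[
\sum_{i\in I}\chi(\tau_i-\tau_{i_0})\sum_QQ(\lambda+\tau_i-\tau_{i_0})\frac{\partial P}{\partial X_{i,Q}}(\xi)=0\quad\text{in }\CC_T.
\]
For $i\ne i_0$, the number $\pi(\tau_i-\tau_{i_0})$ is infinitely close to $\rho_i-\rho_{i_0}\notin\ZZ+\ZZ w$. So $\tau_i-\tau_{i_0}$ is not standard, and its first coordinate is positive and infinite. By \eqref{size}, the term of index $i$ is infinitesimal. Taking standard parts, we get
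\[
\sum_QQ(\lambda)\frac{\partial P}{\partial X_{i_0,Q}}(\xi)=0\qquad\text{for every }\lambda\in\ZZ^2.
\]
Hence all the $\partial P/\partial X_{i_0,Q}$ vanish at $\xi$. Since $P$ has least degree, they vanish identically. This contradicts $i_0\in I$, and proves theorem \ref{deriv}. \qed

\subsection{Proof of the corollaries.}

The number $f_{w,\rho}(\alpha,1)$ differs from $\sum\lfloor lw+\rho\rfloor\alpha^l$ by finitely many terms. So corollary 1 is a case of theorem \ref{normal}.

\medskip\noindent\textbf{Corollary 2.} Suppose that $g$ makes $(w',\alpha',1)$ commensurable with $(w,\alpha,1)$. Then $g$ preserves the line $l=0$, which is the kernel of $\log|\chi|$. So $w\in\QQ+\QQ w'$. Each class therefore involves a single slope $w=w_j$, with intercept $\rho=\rho_j$, and the matrices $g_i$ are positive rational scalars $a_i$. The symbols are
\[
\Sy_i=\sum_{l,h}\alpha_i^lX^{a_i(h-lw-\rho)}.
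\]
Suppose that $\sum c_i\Sy_i=0$, where the sum is non-empty and all $c_i\ne0$. Let $a$ be the least $a_i$. If $\rho\notin\QQ+\QQ w$, put $h_0=0$. If $\rho=\rho'+\rho''w$ with $\rho',\rho''\in\QQ$, choose $h_0\in\ZZ$ with $|h_0-\rho'|$ non-zero and minimal. In both cases the exponent $a(h_0-lw-\rho)$ occurs in no $\Sy_i$ with $a_i>a$. Thus $\sum_{a_i=a}c_i\alpha_i^l=0$ for all $l\in\ZZ$. This is impossible, since the $\alpha_i$ are distinct.

\medskip\noindent\textbf{Corollary 3.} Each matrix $g_i$ has $(1,w)$ as an eigenvector. Since $w$ is not quadratic, $g_i$ is a positive rational scalar $a_i$. By theorem \ref{main}, for each class $\mathcal J$ and each $\lambda\in\QQ^2$,
\[
\sum_{i\in\mathcal J,\ \lambda\in a_i\ZZ^2}c_i\,\chi_i(\lambda/a_i)=0.
\]
Summing over all classes and over the cone $0<h\le lw'$ gives the result.

\medskip\noindent\textbf{Remark.} When all the intercepts are zero, the relations between symbols are defined over $\QQ$, as in theorem 1. The argument is the one used in \cite{P}. In a given class, extend $\chi$ to a character of the lattice $\Lambda_0=\ZZ^2+\sum g_i\ZZ^2$, and divide the coefficient of $X^{\pi(\lambda)}$ by $\chi(\lambda)$. Up to sign, each symbol becomes a character of a subgroup of a fixed finite quotient of $\Lambda_0$, extended by zero. The Fourier transform of such a function has rational values.

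\subsection{Other problems.}

After a change of basis, the sum of an algebraic character over any half-plane with irrational slope, in the sense of section \ref{half}, is a value $f_{w,\rho}(u,v)$. The sum over a plane cone with two irrational edges is, modulo $\Qb$, the sum of two such values. So theorem \ref{main} also describes the relations between values of Hecke's geometric series at algebraic points, which is Problem (1) of \cite{P}.

Two questions remain open.

\medskip\noindent\textbf{Problem (1).} Remove the hypothesis on $w_1$ from theorem \ref{deriv}. The difficulty lies in the second case of the proof of proposition \ref{alg}: when derivatives are present, the limiting direction $c$ need not be algebraic.

\medskip\noindent\textbf{Problem (2).} Solve Masser's problem at points with transcendental coordinates. Our method uses heights throughout and says nothing about this case.

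\end{document}
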